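# Thin commutators: an elementary proof that nonabelian nilpotent groups do not embed into $L^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eriksson-Bique, Gartland, Le Donne, Naples and Nicolussi Golo proved that a simply connected nilpotent Lie group embeds quasi-isometrically into $L^1$ if and only if it is abelian. We give a short proof that uses only calculus and the Baker–Campbell–Hausdorff formula. It needs no cut measures, sets of finite perimeter, blow-ups or asymptotic cones. The same proof shows that, in every nonabelian such group, the ball of radius $\rho$ has $L^1$-distortion at least a constant multiple of $(\log\rho/\log\log\rho)^{1/4}$.

## 1. Introduction

Let $G$ be a connected, simply connected nilpotent Lie group with a left-invariant Riemannian distance $d$. Let $L^1=L^1(\Omega)$ for any measure space $\Omega$. A map $f:G\to L^1$ is a *quasi-isometric embedding* if, after multiplication by a positive constant, it satisfies

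$$\|f(x)-f(y)\|\le d(x,y)+1,\tag{1}$$

$$d(x,y)\le L\,\big(\|f(x)-f(y)\|+1\big)\tag{2}$$

for some $L$ and all $x,y$.

**Theorem 1** (Eriksson-Bique, Gartland, Le Donne, Naples, Nicolussi Golo [5]). *$G$ embeds quasi-isometrically into $L^1$ if and only if $G$ is abelian.*

### Previous results

Cheeger and Kleiner [2] proved the Heisenberg case using cut measures and the structure theory of sets of finite perimeter [7]. Their second proof [3] uses metric differentiation and a classification of monotone sets. Cheeger, Kleiner and Naor [4] made the result quantitative. Naor and Young determined the $L^1$-distortion of balls of radius $\rho$ in the discrete Heisenberg groups. It is of order $(\log\rho)^{1/2}$ in dimension at least five [10], and of order $(\log\rho)^{1/4}$ in dimension three [11].

These results do not cover the general case, because Heisenberg subgroups of $G$ need not be quasi-isometrically embedded. To my knowledge, the only previous proof of Theorem 1 is that of [5]. It passes to a Carnot group by the theorems of Pansu [12] and Kakutani, and extends the differentiation theory of [2]. It then blows up cut measures repeatedly, using the work of Ambrosio, Kleiner and Le Donne [1] on iterated tangents. It gives no rate. Ryoo [13] proved sharp rates for general $G$ and uniformly convex targets, and posed the quantitative problem for $L^1$.

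### What is new

We give a self-contained, elementary proof of the following stronger statement.

**Theorem 2.** *Let $G$ be nonabelian. There is a constant $C=C(G,d)$ with the following property. If $f:G\to L^1$ satisfies (1) and $0<\varepsilon\le\frac12$, then there are $x,y\in G$ with*

$$\|f(x)-f(y)\|+1\le C\sqrt\varepsilon\;d(x,y).$$

*Both points can be taken within distance $\varepsilon^{-C/\varepsilon^2}$ of the identity.*

Theorem 1 follows at once. If $G$ is nonabelian, Theorem 2 contradicts (2) for small $\varepsilon$. If $G$ is abelian, it is a Euclidean space, and any injective linear map into $L^1[0,1]$ is biLipschitz.

The bound on the location of $x$ and $y$ costs no extra work, and it gives a rate.

**Corollary 3.** *Let $G$ be nonabelian and let $\rho$ be large. If a map from a ball of radius $\rho$ in $G$ to $L^1$ satisfies (1) and (2), then*

$$L\ge c(G,d)\Big(\frac{\log\rho}{\log\log\rho}\Big)^{1/4},\qquad\text{where } c(G,d)>0.$$

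This appears to be the first rate valid for all nonabelian $G$. By [11], the exponent $1/4$ cannot be improved in this generality.

### The idea

Suppose that, on a box of size $R$, the gradient of a real function has average length at most $1$ and points essentially in one direction $\nu$. Fix a bracket $Z=[X,Y]$. Rotating $X,Y$ in their plane does not change $Z$, so we may assume $Y\perp\nu$.

We can reach $\exp(\varepsilon R^2Z)$ by a thin commutator path. It travels about $R$ in the direction $Y$, which is almost free, and only about $\varepsilon R$ in the direction $X$. So the function changes by about $\varepsilon R$ between points at distance about $\sqrt\varepsilon R$.

*The path depends on $\nu$, but its endpoint does not.* Hence each coordinate of an $L^1$-valued map can use its own path. Section 3 turns this into an inequality. Section 4 finds a suitable box by the pigeonhole principle.

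Several ingredients have precedents. The quantity (3) below is a version of De Giorgi's excess. Choosing a scale at which a triangle inequality is nearly an equality is the principle of coarse differentiation [3, 4, 6]. Scalar inequalities are integrated to give $L^1$-valued ones in [10, 11], and long thin regions are central to [11].

## 2. Notation and classical facts

From now on $G$ is nonabelian. Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $(G,d)$.

Identify $G$ with its Lie algebra $\mathfrak g$ by the exponential map. The product is then given by the Baker–Campbell–Hausdorff (BCH) polynomial

$$x*y=x+y+\tfrac12[x,y]+\cdots.$$

The identity is $0$, the inverse of $x$ is $-x$, and Lebesgue measure is invariant under left and right translations. We write $\mathbb E_S$ for the average over a set $S$. The metric comes from an inner product on $\mathfrak g$, with norm $|\cdot|$, and the curve $t\mapsto x*tA$ has speed $|A|$.

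Let $\mathfrak g=\mathfrak g^1\supsetneq\dots\supsetneq\mathfrak g^{s+1}=0$ be the lower central series, so $s\ge2$. Write $x=x_1+\dots+x_s$, where $x_j\in\mathfrak g^j$ is orthogonal to $\mathfrak g^{j+1}$. For $R\ge1$ define a norm on $\mathfrak g$ and its unit ball by

$$|x|_R=\max_j R^{-j}|x_j|,\qquad Q_R=\{x:|x|_R\le1\}.$$

We call $Q_R$ a *box*. The notation $tQ_R$ always means the ordinary scalar multiple.

The next two lemmas are classical (compare [8]). We include proofs for completeness.

**Lemma 4.** *For every real Lie polynomial $P$ there are real numbers $c_i$ and indices $k_i$ such that*

$$P(A_1,\dots,A_m)=(c_1A_{k_1})*\dots*(c_NA_{k_N})\qquad\text{for all }A_1,\dots,A_m\in\mathfrak g.$$

*Proof.* Call such a product a word. Suppose all terms of $P$ have degree at least $j$. We use downward induction on $j$, the case $j>s$ being trivial.

The degree $j$ part of $P$ is a sum of iterated brackets of multiples of the variables. Replace Lie brackets by group commutators and the sum by a product. By BCH, the resulting word $W$ agrees with $P$ up to terms of degree greater than $j$. So $W^{-1}*P$ is a word by induction, and hence so is $P$. ∎

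**Lemma 5.** *There is $K\ge1$ such that the following hold for all $R\ge1$.*

**(a)** *If $x,y\in Q_R$, then each of $\;x*y-x$, $\;y*x-x\;$ and $\;x*y*x^{-1}$ has $|\cdot|_R$-norm at most $K|y|_R$.*

**(b)** *Let $F$ be a continuous map from $G$ to the unit ball of a Banach space, let $0<t\le1$, and let $y\in G$. The averages of $F$ over $(tQ_R)*y$ and over $y*(tQ_R)$ differ from its average over $tQ_R$ by $O(|y|_R/t)$.*

**(c)** *$d(0,x)\lesssim R$ for all $x\in Q_R$.*

**(d)** *$|x_2|\lesssim d(0,x)+d(0,x)^2$ for all $x\in G$.*

*Proof.* (a) Since $[\mathfrak g^i,\mathfrak g^j]\subset\mathfrak g^{i+j}$, we have $|[x,y]|_R\lesssim|x|_R|y|_R$ uniformly in $R\ge1$. Each of the three expressions is a fixed Lie polynomial in which every term contains $y$.

(b) We may assume $|y|_R\le t$. The three sets have the same volume. By (a), they all lie in $(t+K|y|_R)Q_R$, whose volume is larger by the factor $(1+K|y|_R/t)^{\dim G}=1+O(|y|_R/t)$.

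(c) The space $\mathfrak g^j$ is spanned by brackets of $j$ basis vectors, and $x_j$ is a combination of these with coefficients $O(R^j)$. Distributing the coefficients among the entries of the brackets gives $x=P(A_1,\dots,A_m)$, with $P$ fixed and $|A_i|\lesssim R$. Now apply Lemma 4.

(d) Let $x(t)$ be a unit speed curve from $0$. Let $A(t)$ be its velocity, left-translated to the identity. By BCH, $\dot x=A+\frac12[x_1,A]$ modulo $\mathfrak g^3$. So $|x_1(t)|\le t$ and $|\dot x_2(t)|\lesssim1+t$. Integrate in $t$. ∎

**Gradients.** For smooth $w:G\to\mathbb R$, define $\nabla w(x)\in\mathfrak g$ by

$$\langle\nabla w(x),A\rangle=\tfrac{d}{dt}\big|_{t=0}\,w(x*tA).$$

This gradient commutes with left translations.

Call $v:G\to L^1$ *tame* if, on every bounded set, it is a finite sum $\sum w_i(x)f_i$ with $w_i$ smooth and $f_i\in L^1$. Its coordinates $v_\omega(x)=v(x)(\omega)$ are then smooth. Their gradients form an element $\nabla v(x)$ of $L^1(\Omega;\mathfrak g)$, with norm

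$$\|\nabla v(x)\|=\int_\Omega|\nabla v_\omega(x)|\,d\omega.$$

If $\|\nabla v\|\le1$ everywhere, then $v$ is $1$-Lipschitz. Define the *excess* of $v$ on $Q_R$ by

$$\Delta_R(v)=\mathbb E_{Q_R}\|\nabla v\|-\big\|\mathbb E_{Q_R}\nabla v\big\|\ \ge0.\tag{3}$$

## 3. The thin commutator inequality

Since $\mathfrak g^2\ne\mathfrak g^3$, we can fix orthonormal vectors $X_0,Y_0$ such that $Z=[X_0,Y_0]$ has $Z_2\ne0$.

**Proposition 6.** *There is $c=c(G,d)>0$ with the following property. Let $R\ge1$, $0<\varepsilon\le1$ and $z=c^2\varepsilon R^2Z$. Then $(\frac12Q_R)*z\subset Q_R$, and every tame $v:G\to L^1$ satisfies*

$$\mathbb E_{x\in\frac12Q_R}\|v(x*z)-v(x)\|\ \lesssim\ \varepsilon R\;\mathbb E_{Q_R}\|\nabla v\|+\frac R\varepsilon\,\Delta_R(v).\tag{4}$$

*Proof.* Each term in (3) and (4) is the integral over $\omega$ of the corresponding term for $v_\omega$, and $z$ does not depend on $\omega$. So it suffices to prove (4) for a smooth real function $w$.

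Write $Q=Q_R$. Choose a unit vector $\nu$ with

$$\langle\mathbb E_Q\nabla w,\nu\rangle=|\mathbb E_Q\nabla w|.$$

Rotate $X_0,Y_0$ in their plane to get an orthonormal pair $X,Y$ with $Y\perp\nu$. We still have $[X,Y]=Z$.

By Lemma 4, fix an identity $[A_1,A_2]=(c_1A_{k_1})*\dots*(c_NA_{k_N})$, and set $c=1/(2K\sum|c_i|)$. Substituting $A_1=c\varepsilon RX$ and $A_2=cRY$ gives

$$z=B_1*\dots*B_N,\qquad \sum_i|B_i|_R\le\frac1R\sum_i|B_i|\le\frac1{2K}.$$

Each $B_i$ is a multiple of $X$ or of $Y$. The multiples of $X$ have total length at most $\varepsilon R$, and those of $Y$ have total length at most $R$.

For $0\le t\le1$ put $p_i(t)=B_1*\dots*B_{i-1}*tB_i$. Then

$$|w(x*z)-w(x)|\le\sum_i\int_0^1\big|\langle\nabla w(x*p_i(t)),B_i\rangle\big|\,dt.$$

By repeated use of Lemma 5(a), right translation by $p_i(t)$ maps $\frac12Q$ into $Q$. In particular this holds for $z=p_N(1)$. Right translations preserve measure, so

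$$\int_{\frac12Q}|w(x*z)-w(x)|\,dx\le\varepsilon R\int_Q|\nabla w|+R\int_Q|\langle\nabla w,Y\rangle|.\tag{5}$$

Since $|\nu\pm\varepsilon Y|=\sqrt{1+\varepsilon^2}\le1+\varepsilon^2$, we have pointwise

$$\langle\nabla w,\nu\rangle+\varepsilon|\langle\nabla w,Y\rangle|\le(1+\varepsilon^2)|\nabla w|.$$

Averaging over $Q$ and using the choice of $\nu$ gives

$$\mathbb E_Q|\langle\nabla w,Y\rangle|\le\varepsilon\,\mathbb E_Q|\nabla w|+\varepsilon^{-1}\Delta_R(w).$$

Insert this into (5) and divide by $\operatorname{vol}(\frac12Q)=2^{-\dim G}\operatorname{vol}(Q)$. ∎

## 4. Finding a box with small excess

**Proposition 7.** *Let $u:G\to L^1$ be tame with $\|\nabla u\|\le1$, and let $0<\varepsilon\le\frac12$. Then there are $g\in G$, $R\ge1/\varepsilon$ and a tame map $v$ with $\|\nabla v\|\le1$ such that*

$$\sup_{x\in Q_R}\|v(x)-u(g*x)\|\lesssim\varepsilon R\qquad\text{and}\qquad\Delta_R(v)\lesssim\varepsilon^2.$$

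*Moreover, $R+d(0,g)\lesssim\varepsilon^{-4s/\varepsilon^2}$.*

*Proof.* Put $\eta=\varepsilon^s\le\varepsilon^2$ and $n=\lceil\varepsilon^{-2}\rceil$. Define

$$M(g,R)=\big\|\mathbb E_{x\in Q_R}\nabla u(g*x)\big\|\in[0,1].$$

**Choice of the box.** Start with $(g,R)=(0,\eta^{-2n})$. Whenever some $g'\in g*Q_R*Q_R$ satisfies

$$M(g',\eta^2R)>M(g,R)+\varepsilon^2,$$

replace $(g,R)$ by $(g',\eta^2R)$. After $n$ replacements we would have $M>1$. So the process stops earlier, at a pair $(g,R)$ with $r:=\eta^2R\ge1$. In particular $R\ge1/\varepsilon$.

By Lemma 5(c), each replacement moves $g$ by at most a constant times the current $R$. Summing a geometric series gives $R+d(0,g)\lesssim\eta^{-2n}\le\varepsilon^{-4s/\varepsilon^2}$.

Replacing $u$ by $u(g*\cdot)$, we may assume $g=0$. Because the process has stopped,

$$M(h*x,r)\le M(0,R)+\varepsilon^2\qquad\text{for all }h,x\in Q_R.\tag{6}$$

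Define

$$v(x)=\mathbb E_{h\in\eta Q_R}\,u(h*x),\qquad\text{so that}\qquad\nabla v(x)=\mathbb E_{h\in\eta Q_R}\nabla u(h*x).$$

Then $v$ is tame and $\|\nabla v\|\le1$.

**The map $v$ is close to $u$.** Let $x\in Q_R$ and $h\in\eta Q_R$. By Lemma 5(a),

$$x^{-1}*h*x\in K\varepsilon^sQ_R\subset Q_{K\varepsilon R}.$$

So $d(x,h*x)\lesssim\varepsilon R$ by Lemma 5(c). Since $u$ is $1$-Lipschitz, $\|v(x)-u(x)\|\lesssim\varepsilon R$.

**Lower bound for the mean gradient.** For $h\in\eta Q_R$, Lemma 5(b) with $t=1$ shows that the averages of $\nabla u$ over $h*Q_R$ and over $Q_R$ differ by $O(\eta)$. Averaging over $h$ gives

$$\big\|\mathbb E_{Q_R}\nabla v\big\|\ge M(0,R)-O(\eta).\tag{7}$$

**Pointwise upper bound for the gradient.** Let $x\in Q_R$ and $a\in Q_r\subset\eta^2Q_R$. Put $y=x*a*x^{-1}$. Then $h*x*a=h*y*x$, and $|y|_R\le K\eta^2$ by Lemma 5(a). Lemma 5(b), with $t=\eta$ and $F(h)=\nabla u(h*x)$, therefore gives

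$$\big\|\nabla v(x)-\mathbb E_{h\in\eta Q_R}\nabla u(h*x*a)\big\|\lesssim\eta.$$

Average over $a\in Q_r$, exchange the two averages, and use (6):

$$\|\nabla v(x)\|\le\mathbb E_{h\in\eta Q_R}M(h*x,r)+O(\eta)\le M(0,R)+\varepsilon^2+O(\eta).\tag{8}$$

Together, (7) and (8) give $\Delta_R(v)\le\varepsilon^2+O(\eta)\lesssim\varepsilon^2$. ∎

## 5. Proof of Theorem 2

First we smooth $f$ in the standard way. Let $S$ be a maximal $1$-separated subset of $G$. By comparing volumes, every ball of radius $2$ contains $O(1)$ points of $S$. Fix a smooth $\chi\ge0$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Put

$$\phi_p(x)=\frac{\chi(p^{-1}*x)}{\sum_{q\in S}\chi(q^{-1}*x)},\qquad u(x)=\sum_{p\in S}\phi_p(x)f(p).$$

Then $u$ is tame and $|\nabla\phi_p|\lesssim1$. Since $\sum_p\phi_p=1$, we have $\nabla u(x)=\sum_p\big(f(p)-f(x)\big)\nabla\phi_p(x)$. So (1) gives $\|u-f\|\le3$ and $\|\nabla u\|\lesssim1$. Dividing $f$ and $u$ by a constant, which affects only the value of $C$, we may assume $\|\nabla u\|\le1$.

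Take $g,R,v$ from Proposition 7, and let $z=c^2\varepsilon R^2Z$. The right side of (4) is $O(\varepsilon R)$. Hence there is a point $a$, with $a$ and $a*z$ both in $Q_R$, such that

$$\|v(a*z)-v(a)\|\lesssim\varepsilon R.$$

Put $x=g*a$ and $y=g*a*z$. Since $\varepsilon R\ge1$, the maps $v$ and $f(g*\cdot)$ differ by $O(\varepsilon R)$ on $Q_R$. Therefore

$$\|f(x)-f(y)\|+1\lesssim\varepsilon R.$$

On the other hand, $|z_2|\gtrsim\varepsilon R^2\ge1$, so Lemma 5(d) gives

$$d(x,y)=d(0,z)\gtrsim\sqrt\varepsilon\,R.$$

These two estimates give the inequality in Theorem 2.

Finally, $x$ and $y$ lie within distance $d(0,g)+O(R)\lesssim\varepsilon^{-4s/\varepsilon^2}$ of the identity. As $\varepsilon\le\frac12$, this distance is at most $\varepsilon^{-C/\varepsilon^2}$ once $C$ is large enough. This proves Theorem 2, and with it Theorem 1. ∎

## 6. Consequences

**Proof of Corollary 3.** Replacing $\rho$ by $2\rho$ changes only the constant. So assume that $f$ is defined on $B(0,2\rho)$ and that $f(0)=0$.

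Let $\theta:G\to[0,1]$ be $(1/\rho)$-Lipschitz, equal to $1$ on $B(0,\rho)$ and equal to $0$ outside $B(0,2\rho)$. Since $\|f\|\le2\rho+1\le3\rho$, the map $\frac14\theta f$, extended by zero, satisfies (1) on all of $G$.

Apply Theorem 2 to this map with $\varepsilon^2=C\log\log\rho/\log\rho$. For large $\rho$ we have $\varepsilon\le\frac12$ and $\varepsilon^{-C/\varepsilon^2}<\rho$. We obtain $x,y\in B(0,\rho)$ with

$$\|f(x)-f(y)\|+1\le4C\sqrt\varepsilon\,d(x,y).$$

By (2), $L\ge1/(4C\sqrt\varepsilon)$. ∎

**Carnot groups.** The Carnot–Carathéodory distance on a Carnot group is quasi-isometric to $d$, since both are proper left-invariant geodesic distances inducing the manifold topology. So Theorem 1 also yields the biLipschitz theorem of [5]: *a Carnot group that embeds biLipschitzly into $L^1$ is abelian.* This includes the non-embedding theorem of Cheeger and Kleiner [2].

**Finitely generated groups.** By the theorems of Gromov [9] and Malcev, a finitely generated group of polynomial growth that is not virtually abelian is quasi-isometric to some nonabelian $G$. Composing with this quasi-isometry and applying Corollary 3 shows that its word balls of large radius $\rho$ have $L^1$-distortion at least a constant multiple of $(\log\rho/\log\log\rho)^{1/4}$.
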